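# The corona theorem fails for the ball and the bidisc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the corona theorem fails for the ball and the polydisc in every dimension $d\ge2$, and for every bounded domain in $\mathbb C^d$ with $C^2$ boundary. For each such domain $\Omega$, the algebra $H^\infty(\Omega)$ has $H^\infty(U)$ as a retract for every simply connected domain $U$ in a separable Banach space. It follows that these spaces $H^\infty(\Omega)$ fail the approximation property and are all isomorphic as Banach spaces.

## 1. Introduction

Carleson [Ca] proved that if $f_1,\dots,f_n\in H^\infty(\mathbb D)$ and $\inf\sum|f_j|>0$, then $\sum f_jg_j=1$ for some $g_j\in H^\infty(\mathbb D)$. The corona problem in several variables asks whether the same holds on the ball $\mathbb B_d$ and the polydisc $\mathbb D^d$.

The known counterexamples live on specially built spaces. These include Cole's Riemann surface (see [Ga]) and the pseudoconvex domains of Sibony [Si] and Fornæss–Sibony [FS]. The last of these is strictly pseudoconvex except at one point.

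In the positive direction, there are solutions in BMOA [Va] and $H^p$, $p<\infty$ [Am], on the ball, and in $H^p$ on the polydisc [Li]. The corona theorem holds for the Drury–Arveson multiplier algebra [CSW]. Xing [Xi] recently solved the $H^p$ problem for $p\le2$ on all bounded $C^2$ pseudoconvex domains, and records the $H^\infty$ problem for the ball as open. Positive solutions have been announced, for example in [KR, Pa]. Theorem A contradicts those claims.

In the next three statements, **$d\ge2$, and $\Omega\subset\mathbb C^d$ is the polydisc or a bounded domain with $C^2$ boundary**, such as the ball.

**Theorem A.** *For every $0<\delta<1$ there are $f_1,f_2\in H^\infty(\Omega)$ with $\delta<|f_1|^2+|f_2|^2<1$ on $\Omega$ such that $f_1g_1+f_2g_2=1$ has no solution $g_1,g_2\in H^\infty(\Omega)$.*

Write $\Omega\succ U$ if there are a holomorphic map $F:\Omega\to U$ and a contractive unital homomorphism $\Phi:H^\infty(\Omega)\to H^\infty(U)$ such that
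$$\Phi(f\circ F)=f\qquad(f\in H^\infty(U)).$$
This relation is transitive, and it holds when $U$ is a holomorphic retract of $\Omega$.

**Theorem B.** *We have $\Omega\succ U$ for every simply connected domain $U$ in a separable complex Banach space.*

**Corollary C.** *The dual of every separable Banach space is isometric to a $1$-complemented subspace of $H^\infty(\Omega)$. In particular, $H^\infty(\Omega)$ fails the approximation, Dunford–Pettis and Grothendieck properties, and its dual has no finite cotype. All these spaces $H^\infty(\Omega)$, in all dimensions $d\ge2$, are isomorphic as Banach spaces.*

By contrast, Bourgain proved that $H^\infty(\mathbb D)$ has the Dunford–Pettis and Grothendieck properties and that its dual has cotype 2 [B1, B2]. He also proved that polydisc algebras in different dimensions are not isomorphic [B3].

*Proof of Theorem A from Theorem B.* Take the simply connected shell $U=\{w\in\mathbb C^2:\delta<|w|^2<1\}$ and put $(f_1,f_2)=F$. A solution would give $w_1\Phi(g_1)+w_2\Phi(g_2)=1$ on $U$. By Hartogs' theorem this identity extends to the ball, which is absurd at $w=0$. ∎

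*Proof of Corollary C from Theorem B.* Let $U$ be the open unit ball of a separable space $E$. The maps $x^*\mapsto x^*\circ F$ and $g\mapsto(\Phi g)'(0)$ are contractions whose composition is the identity of $E^*$. For the second assertion take $E^*=B(\ell^2)$, which fails the approximation property [Sz], and then $E^*=\ell^2$ and $E^*=\ell^1$.

Let $A,A'$ be two of the spaces $H^\infty(\Omega)$. Each is weak-$*$ closed in the corresponding $L^\infty(\Omega)$, so $Z=\ell^\infty(A\oplus A')$ has a separable predual. Thus $A\cong Z\oplus A_1$ for some $A_1$, and
$$A\cong Z\oplus Z\oplus A_1\cong Z\oplus A\cong Z.$$
Likewise $A'\cong Z$. ∎

**The idea.** Clouâtre and Hartz [CH] showed that the Gleason–Whitney theorem fails on the ball and polydisc, because these domains contain analytic discs whose boundary circles carry singular representing measures. We exploit the same discs, which we call lines.

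If a holomorphic map is constant on a line, we can graft small copies of it along that line at arbitrarily many scales, without leaving a prescribed target $U$. Iterating along a connected union of lines, we force *every* bounded holomorphic function to be almost constant on some copy of that union. We do this for one value of the map after another. In the limit, every bounded holomorphic function becomes a function of the map.

Several ingredients are classical. The use of forced analytic continuation goes back to Sibony [Si]. Limits of compositions with automorphisms are Hoffman's device [Ho], and nontangentially dense sets are used as in [BSZ]. We also use standard peak function techniques, Pinchuk's scaling method and, above, Pełczyński's decomposition method.

Sections 2–4 treat $\mathbb B_2$, Section 5 completes the case of the bidisc, and Section 6 treats the other domains. Section 7 answers a question from [CH].

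## 2. Patterns

We treat two cases together. Let $\mathbb H$ be the upper half-plane and $\mathbb B=\mathbb B_2$. We write $|\cdot|$ for norms of vectors and $\|\cdot\|$ for supremum norms.

**Case (B).** Here $\Omega=\mathbb B$, $\Gamma=\operatorname{Aut}(\mathbb B)$, and $U$ is a simply connected domain in a separable Banach space $E$. A *line* is a nonempty intersection of $\mathbb B$ with a complex affine line. A map is *admissible* if it is holomorphic on $\mathbb B$, continuous on $\overline{\mathbb B}$, and sends $\overline{\mathbb B}$ into $U$.

Besides the ball coordinates $\zeta$ we use
$$z=i\frac{1+\zeta_1}{1-\zeta_1},\qquad w=\frac{i\zeta_2}{1-\zeta_1},$$
in which $\mathbb B=\{\operatorname{Im}z>|w|^2\}$. In these coordinates put
$$\ell(\lambda)=(\lambda,0),\qquad \sigma_{x,y}(z,w)=(x+yz,\sqrt y\,w)\qquad(x\in\mathbb R,\ y>0).$$

**Case (D).** Here $\Omega=\mathbb H^2$, $\Gamma=\operatorname{Aut}(\mathbb H)^2$, and $U=\mathbb B\subset E=\mathbb C^2$. A *line* is the graph of an automorphism of $\mathbb H$.

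Let $\mathcal A$ be the $\Gamma$-invariant algebra of bounded holomorphic functions that extend continuously to $((\mathbb H\cup\mathbb R)\setminus Z)^2$ for some finite $Z\subset\mathbb R$. A map $F$ is *admissible* if its components lie in $\mathcal A$ and $\|F\|<1$. Put
$$\ell(\lambda)=(\lambda,\lambda),\qquad \sigma_{x,y}(z_1,z_2)=(x+yz_1,x+yz_2).$$

In both cases let $L_0=\ell(\mathbb H)$ and $o=\ell(i)$. Then $\sigma_{x,y}\in\Gamma$ preserves $L_0$ and sends $o$ to $\ell(x+iy)$. The group $\Gamma$ is transitive on lines, and the stabilizer of $L_0$ is transitive on its boundary circle. The closure of any other line meets that circle in a finite set.

A *pattern* is a finite set of pairs $(L,c)$, where $L$ is a line and $c\in U$ is its *colour*. An admissible map *realizes* the pattern if it is identically $c$ on $L$ for each such pair. The group $\Gamma$ acts on patterns and preserves realizability. For finite $T\subset\Gamma$ write $T\mathcal P=\bigcup_{\sigma\in T}\sigma\mathcal P$.

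A *model* is a realizable pattern that contains $L_0$ and in which no other line has $\ell(\infty)$ in its closure. Any realizable pattern can be moved by $\Gamma$ to a model, with any chosen line going to $L_0$.

The following two propositions are proved in Sections 4 and 5.

**Proposition 1 (grafting).** *For every model $\mathcal M\ni(L_0,c)$ there is $R>0$ with the following property. Suppose that $H$ realizes a pattern $\mathcal P\ni(L_0,c)$. Then there is a finite set $Z\subset\mathbb R$ such that, for every compact $J\subset\mathbb R\setminus Z$ and all sufficiently small $y>0$, the pattern*
$$\mathcal P\ \cup\bigcup_{x\in J\cap Ry\mathbb Z}\sigma_{x,y}\mathcal M$$
*is realized by a map $H_y$. Moreover, $H_y\to H$ locally uniformly as $y\to0$.*

It is essential that $R$ does not depend on $\mathcal P$ or $H$.

**Proposition 2 (connecting).** *A realizable pattern in which the colour $c$ occurs is contained in a realizable pattern whose lines of colour $c$ have connected union in $\Omega$.*

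## 3. Construction of the homomorphism

**Lemma 3.** *Let $H$ realize $\mathcal P$, and let $\mathcal Q$ be a realizable pattern sharing a colour with $\mathcal P$. Given a compact set $K\subset\Omega$ and $\varepsilon>0$, some pattern $\mathcal P\cup\sigma\mathcal Q$ with $\sigma\in\Gamma$ is realized by a map within $\varepsilon$ of $H$ on $K$.*

*Proof.* In each pattern move a line of the shared colour to $L_0$, making $\mathcal Q$ a model. Apply Proposition 1 with $J$ an interval, and move back. ∎

A point on a line of a realizable pattern has a well-defined colour. The next lemma is the main step.

**Lemma 4.** *Let $\mathcal P$ be realizable, let $S$ be a finite set of points on its lines, and let $N\ge1$ and $\varepsilon>0$. There is a finite set $T\subset\Gamma$ such that $T\mathcal P$ is realizable and the following holds. For every holomorphic $g:\Omega\to\mathbb C^N$ with Euclidean norm $|g|\le1$, some $\sigma\in T$ satisfies*
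$$|g(\sigma a)-g(\sigma b)|<\varepsilon\quad\text{whenever $a,b\in S$ have the same colour.}\tag{1}$$

*Proof.* We first obtain (1) for a single colour $c$. By Proposition 2, and after applying an element of $\Gamma$, we may assume that $\mathcal P$ is a model, that $L_0$ has colour $c$, and that the union $V$ of the lines of colour $c$ is connected. Let $R$ be the constant of this model. For each line $L$ fix $\gamma_L\in\Gamma$ with $\gamma_LL_0=L$.

We construct finite sets $\{\mathrm{id}\}=\Sigma_0\subset\Sigma_1\subset\cdots\subset\Gamma$ with every $\Sigma_j\mathcal P$ realizable. A *task* is a pair $(L,m)$, where $L$ is a line of colour $c$ in the current pattern $\Sigma_j\mathcal P$ and $m\in\mathbb N$. To perform it, apply Proposition 1 to graft the model $\mathcal P$ onto $\gamma_L^{-1}\Sigma_j\mathcal P$, with these choices:

- $J\subset[-m,m]\setminus Z$ is a finite union of nondegenerate closed intervals whose complement in $[-m,m]$ has measure less than $2^{-m}$;
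- $y<1/m$ is small enough for Proposition 1, and $Ry$ is less than the length of each interval of $J$.

Form $\Sigma_{j+1}$ by adding the elements $\gamma_L\sigma_{x,y}$ for $x\in J\cap Ry\mathbb Z$. Each step creates only finitely many lines, so we can order the steps so that every task is eventually performed. Let $\Sigma=\bigcup_j\Sigma_j$.

Fix a line $L$ of colour $c$ in some $\Sigma_j\mathcal P$. By the Borel–Cantelli lemma, almost every real number lies in the set $J$ of the task $(L,m)$ for all large $m$. Every point of that set is within $Ry$ of one of the chosen points $x$. Hence almost every real number is a nontangential limit of the points $x+iy$ used for $L$. Fatou's theorem, applied to $g\circ\gamma_L\circ\ell$, gives
$$\sup_L|g|\le M:=\sup_{\sigma\in\Sigma}|g(\sigma o)|.$$
Thus $|g\circ\sigma|\le M$ on $V$ for all $\sigma\in\Sigma$.

By Montel's theorem there are $\sigma_n\in\Sigma$ such that $|g(\sigma_no)|\to M$ and $g\circ\sigma_n$ converges locally uniformly to a map $g_\infty$. Then $|g_\infty|\le M$ on $V$, with equality at $o$. The maximum principle makes $g_\infty$ constant on $L_0$, then on each line of $V$ meeting $L_0$, and so on. Since $V$ is connected, $g_\infty$ is constant on $V$.

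Therefore every $g$ satisfies (1), for the colour $c$, with some $\sigma\in\Sigma$. For fixed $\sigma$ this is an open condition on the compact space of holomorphic maps $g$ with $|g|\le1$. So a finite set $T\subset\Sigma$ suffices.

Now induct on the number of colours treated. Suppose $T_1$ works for $c_1,\dots,c_k$. Apply the one-colour case to $T_1\mathcal P$, $T_1S$ and $c_{k+1}$, obtaining $T_2$. Then $T_2T_1\mathcal P$ is realizable. Given $g$, first choose $\sigma_2\in T_2$ for $g$, and then choose $\sigma_1\in T_1$ for $g\circ\sigma_2$. The element $\sigma_2\sigma_1$ works for $c_1,\dots,c_{k+1}$. ∎

We next specify a set $I\subset\mathbb D$ and holomorphic maps $\kappa:\Omega\to\mathbb D$ and $\iota:\mathbb D\to\Omega$. In case (B), in ball coordinates, put
$$I=\mathbb D,\qquad \kappa(\zeta)=\zeta_1,\qquad \iota(\lambda)=(\lambda,0).$$
In case (D), put
$$I=(-1,1),\qquad\kappa(z)=\tanh\frac{\log z_2-\log z_1}{4},\qquad \iota(\lambda)=\Big(i\frac{1-\lambda}{1+\lambda},\ i\frac{1+\lambda}{1-\lambda}\Big).$$
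For each $a\in I$ there is a line $L^a\ni\iota(a)$ on which $\kappa=a$. It is $\{\zeta_1=a\}$ in case (B), and $\{z_2=(\frac{1+a}{1-a})^2z_1\}$ in case (D).

A *polynomial disc* is a polynomial $\delta:\mathbb C\to E$ with $\delta(\overline{\mathbb D})\subset U$. For finite $A\subset I$, the admissible map $\delta\circ\kappa$ realizes the pattern
$$\mathcal P(\delta,A)=\{(L^a,\delta(a)):a\in A\}.$$

**Lemma 5.** *There are a holomorphic map $F:\Omega\to U$ and a contractive unital homomorphism $g\mapsto\hat g$ from $H^\infty(\Omega)$ to the bounded continuous functions on $U$ such that:*

1. *$\widehat{f\circ F}=f$ for all $f\in H^\infty(U)$;*
2. *for every $g$ and every polynomial disc $\delta$, there is $g_\delta\in H^\infty(\mathbb D)$ with $\|g_\delta\|\le\|g\|$ and $g_\delta=\hat g\circ\delta$ on $I$.*

*Proof.* Let $E_0\subset E$ be a countable dense $\mathbb Q(i)$-linear subspace, and put $U_0=U\cap E_0$. List the polynomial discs with coefficients in $E_0$ as $\delta_1,\delta_2,\dots$. Exhaust $I_0=I\cap\mathbb Q(i)$ by increasing finite sets $A_n\ni0$.

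Suppose that $w,w'\in U_0$, that $t\in(0,1)$ is rational, and that $|w-w'|<t\operatorname{dist}(w,E\setminus U)$. Then
$$\lambda\mapsto w+\lambda(w'-w)/t\tag{2}$$
is in the list. So $w$ and $w'$ occur together as colours of a realizable pattern. Since $U$ is connected, any two points of $U_0$ are joined by a finite chain of such pairs. Repeated use of Lemma 3 therefore gives a realizable pattern $\mathcal P_n$ containing a copy $\gamma_{n,k}\mathcal P(\delta_k,A_n)$, with $\gamma_{n,k}\in\Gamma$, for every $k\le n$.

Apply Lemma 4 to $\mathcal P_n$ with
$$S_n=\{\gamma_{n,k}\iota(a):k\le n,\ a\in A_n\},\qquad N=n,\qquad\varepsilon=1/n,$$
and call the resulting set $T_n$. Its properties are preserved if we replace it by $\sigma T_n$ with $\sigma\in\Gamma$.

All the patterns $T_n\mathcal P_n$ contain the colour $\delta_1(0)$. After such replacements, Lemma 3 inductively gives maps $F_n$ realizing $\bigcup_{j\le n}T_j\mathcal P_j$. We may take $F_{n+1}-F_n$ as small as we please on the $n$-th set of a compact exhaustion of $\Omega$. Hence we can arrange that $F_n$ converges locally uniformly to a map $F$ with values in $U$. On every line of every $T_n\mathcal P_n$, the map $F$ equals the colour of that line.

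Let $\mathcal G$ be an $n$-element subset of the unit ball of $H^\infty(\Omega)$. Applying (1) to $n^{-1/2}(g)_{g\in\mathcal G}$, choose $\sigma_{\mathcal G}\in T_n$ such that
$$|g(\sigma_{\mathcal G}a)-g(\sigma_{\mathcal G}b)|<n^{-1/2}$$
for all $g\in\mathcal G$ and all $a,b\in S_n$ of the same colour. Fix an ultrafilter on the set of all finite $\mathcal G$ that contains every set $\{\mathcal G:\mathcal G\supset\mathcal G_0\}$. Along this ultrafilter define
$$g_k=\lim_{\mathcal G}\ g\circ\sigma_{\mathcal G}\circ\gamma_{|\mathcal G|,k}\circ\iota\in H^\infty(\mathbb D).$$
Each map $g\mapsto g_k$ is a contractive unital homomorphism. If $a,b\in I_0$ and $\delta_k(a)=\delta_l(b)$, then $g_k(a)=g_l(b)$. So the formula $\hat g(\delta_k(a))=g_k(a)$ defines a function $\hat g$ on $U_0$.

The Schwarz lemma, applied along the discs (2), gives
$$|\hat g(w)-\hat g(w')|\le\frac{2\|g\|\,|w-w'|}{\operatorname{dist}(w,E\setminus U)}.$$
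Hence $\hat g$ extends continuously to $U$. Property 1 holds on $U_0$ by construction, and therefore on $U$. Property 2 holds for each $\delta_k$, and follows in general by approximation and Montel's theorem. ∎

**Conclusion in case (B).** Here $I=\mathbb D$, so the continuous function $\hat g$ is holomorphic along complex lines, hence holomorphic. Taking $\Phi g=\hat g$ proves $\mathbb B\succ U$.

**Conclusion in case (D).** Here $I$ is real, so we must extract the holomorphic part of $G=\hat g$.

Property 2 for the discs $w+\lambda v/2$ bounds the real directional derivatives:
$$|\partial_v^kG(w)|\le k!\,2^k\|g\|\qquad(|w|<\tfrac12,\ |v|\le1).$$
These are also distributional derivatives. By polarization, all distributional partial derivatives of order $k$ are bounded by $(2k)^k\|g\|$. So $G$ is real analytic near $0$. Write $G=\sum G_{p,q}$ there, with $G_{p,q}$ homogeneous of bidegree $(p,q)$ in $(w,\bar w)$.

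Fix $w\in\mathbb B$. Cauchy's estimate for the disc $\delta(\lambda)=e^{i\theta}\lambda w$ gives
$$\Big|\sum_{p+q=k}G_{p,q}(w)e^{i(p-q)\theta}\Big|\le\|g\|\quad\text{for all }\theta.$$
Hence $|G_{p,q}(w)|\le\|g\|$, and $\Phi g:=\sum_pG_{p,0}$ is holomorphic on $\mathbb B$. The map $\Phi$ is a unital homomorphism with $\Phi(f\circ F)=f$.

It remains to bound $\Phi g$. For $0<r<1$ put $b(\lambda)=\lambda(\lambda+ir)/(1+r)$ and $\delta=bw$. Since $|b(\lambda)|\le|\lambda|$ on $\mathbb D$, the identity theorem gives
$$g_\delta(\lambda)=\sum_{p,q}G_{p,q}(w)\,b(\lambda)^p\,\overline{b(\bar\lambda)}^{\,q}\qquad(\lambda\in\mathbb D).$$
At $\lambda=ir$ only the terms with $q=0$ survive. So $|\Phi g(-\frac{2r^2}{1+r}w)|\le\|g\|$. These points cover $\mathbb B$, and therefore $\mathbb D^2\succ\mathbb B$.

## 4. Grafting and connecting in the ball

Translate $U$ so that $c=0$. For a finite union $X$ of lines, let $q_X$ be a product of affine functions defining those lines.

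### Proof of Proposition 1 in case (B)

*Step 1: making the model decay.* Let $F$ realize $\mathcal M$, and let $Y$ be the union of its lines other than $L_0$. In ball coordinates $\ell(\infty)=(1,0)$, so we may normalize $q_Y(1,0)=1$. Put
$$e=\Big(1-q_Y\Big(\frac{1+\zeta_1}2\Big)^n\Big)^4.$$
Then $e=1$ on $Y$. As $n\to\infty$, these functions stay bounded and tend to $1$ uniformly outside each neighbourhood of $(1,0)$. Since $F(1,0)=0$, we have $eF\to F$ uniformly. Fix $n$ so large that $eF$ is admissible, and replace $F$ by $eF$. It still realizes $\mathcal M$.

Since $|\zeta-(1,0)|^2\le2|1-\zeta_1|=4/|z+i|$, we now have
$$|e|+|F|\le C|z+i|^{-2}.$$
Below, implied constants depend only on $e$ and $F$.

*Step 2: a row of copies.* Let $J\subset\mathbb R$ be compact, let $y>0$, and let $x,x'$ range over $J\cap Ry\mathbb Z$. Put $e_x=e\circ\sigma_{x,y}^{-1}$, $F_x=F\circ\sigma_{x,y}^{-1}$ and $Y_x=\sigma_{x,y}Y$. Then
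$$t_x:=|e_x|+|F_x|\le\frac{Cy^2}{|z-x+iy|^2}\le C.\tag{3}$$
At each point, the sum of all the $t_x$ except the largest is $O(R^{-2})$. So for large $R$ we have $|e_xe_{x'}|\le\frac12$ whenever $x\neq x'$, and we may define
$$B=\sum_xF_x\prod_{x'\ne x}\frac{1-e_{x'}}{1-e_xe_{x'}},\qquad u=1-\prod_x(1-e_x).$$
On $Y_x$ we have $B=F_x$ and $u=1$. On $L_0$ we have $B=0$.

Each fraction is $1+O(|e_{x'}|)$. Hence $|B|+|u|=O(\sum t_x)=O(1)$, and every value of $B$ is within $O(R^{-2})$ of the compact set $F(\overline{\mathbb B})$. Fix $R$ so large that the values of $B$ stay at distance at least some $\rho>0$ from $E\setminus U$, for all $J$ and $y$.

For fixed $J$ there are at most $C_J/y$ indices when $y\le1$. So (3) shows that $B$ and $u$ tend to $0$ as $y\to0$, uniformly outside each neighbourhood of $\ell(J)$.

*Step 3: attaching the row.* Let $X$ be the union of the lines of $\mathcal P$ other than $L_0$. Let $Z=\{x\in\mathbb R:\ell(x)\in\overline X\}$, and suppose that $J\cap Z=\emptyset$.

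The set $\ell(J)$ is a proper compact subset of the circle $\{|\zeta_1|=1,\ \zeta_2=0\}$, and $q_X$ has no zero on it. Given $\eta>0$, Runge's theorem provides a polynomial $p$ such that $v=1-p(\zeta_1)q_X$ satisfies $|v|<\eta$ on $\ell(J)$. Note that $v=1$ on $X$. Choose a neighbourhood $O$ of $\ell(J)$ in $\overline{\mathbb B}$ on which $|v|<\eta$ and $|H|<\eta$. Put
$$H_y=\frac{(1-u)H+(1-v)B}{1-uv}.$$

On $O$ we have $uv=O(\eta)$ and $H_y=B+O(\eta)$. Fix $\eta$ so small that $H_y$ is defined on $O$ and maps it into $U$, for every $y$. With $v$ and $O$ now fixed, $uv\to0$ and $H_y\to H$ uniformly outside each neighbourhood of $\ell(J)$. So $H_y$ is admissible for small $y$.

Finally, $H_y=H$ on $X$, $H_y=F_x$ on $Y_x$, and $H_y=0$ on $L_0$. ∎

### Proof of Proposition 2 in case (B)

Let $F$ realize the pattern, and let $X$ be the union of all its lines. It suffices to join two given distinct lines $L_1,L_2$ of colour $0$ by a chain of new lines of that colour.

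*Step 1: an arc in the sphere.* Choose $\xi_1\in\partial L_1$ outside the closures of the other lines. The lines that meet a given line orthogonally in the Bergman metric have pairwise disjoint closures: for $\{\zeta_2=0\}$ they are the lines $\{\zeta_1=\text{const}\}$. So at most one of them has $\xi_1$ in its closure. We can therefore choose $\xi_2\in\partial L_2$, outside the closures of the other lines, such that the line through $\xi_1$ and $\xi_2$ meets no line of the pattern orthogonally.

Apply an automorphism so that $\xi_1=(1,0)$ and $\xi_2=(-1,0)$. Now $\zeta_1$ is nonconstant on every line of the pattern. So each boundary circle has at most two points with $\zeta_1$ real. After rotating $\zeta_2$, we may assume that the arc
$$\Lambda=\{(\cos t,\sin t):0\le t\le\pi\}$$
meets $\overline X$ only at its endpoints.

Let $\Lambda^*=\partial\mathbb B\cap\mathbb R^2$. Polynomials in $\zeta$ are dense in the continuous functions on $\Lambda^*$, both scalar and $E$-valued. The function $h=(1+\zeta_1^2+\zeta_2^2)/2$ equals $1$ on $\Lambda^*$, and $|h|<1$ on the rest of $\overline{\mathbb B}$.

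*Step 2: making $F$ small on the arc.* The path $F|_\Lambda$ is a loop in $U$ based at $0$. Since $U$ is simply connected, there is a homotopy $f_s:\Lambda^*\to U$ such that $f_0=F$, $f_1=0$ on $\Lambda$, and $f_s=F$ outside the open arc. Let $K\ni0$ be its compact range. Choose $\rho>0$ so that the $4\rho$-neighbourhood of $K$ lies in $U$.

Choose $0=s_0<\dots<s_m=1$ with $|f_{s_j}-f_{s_{j-1}}|<\rho$. Each $f_{s_j}-F$ vanishes at the zeros of $q_X$ on $\Lambda^*$. So there are $E$-valued polynomials $p_j$, with $p_0=0$, such that
$$|F+q_Xp_j-f_{s_j}|<\rho/2\quad\text{on }\Lambda^*.$$
Define $F_0=F$ and
$$F_j=F_{j-1}+q_X(p_j-p_{j-1})h^{n_j}.$$
Then $F_j=F+q_Xp_j$ on $\Lambda^*$. On a neighbourhood of $\Lambda^*$ independent of $n_j$, the map $F_{j-1}$ is within $\rho$ of $K$ and the added term has norm less than $2\rho$. Elsewhere the added term tends uniformly to $0$ as $n_j\to\infty$. So we can choose the $n_j$ successively to make every $F_j$ admissible. The map $F_m$ realizes the pattern, and $|F_m|<\rho$ on $\Lambda$.

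*Step 3: the chain.* Let $k$ be large. Put $r=\cos(\pi/k)$ and $a_j=(\cos(j\pi/k),\sin(j\pi/k))$, and consider the lines
$$\{\langle\zeta,a_j\rangle=r\},\qquad0\le j\le k.$$
Consecutive lines meet at a point of norm $r/\cos(\pi/(2k))<1$. The line $L_1$ has the form $\zeta_2=\beta(1-\zeta_1)$. It meets the first line in $\mathbb B$, because $r^2+|\beta|^2(1-r)^2<1$ for large $k$. Likewise $L_2$ meets the last line.

The function
$$b=\prod_{j=0}^k\frac{r-\langle\zeta,a_j\rangle}{1-r\langle\zeta,a_j\rangle}$$
vanishes on this chain and satisfies $|b|\le1$. Moreover,
$$|1-b|\le\sum_{j=0}^k\frac{2(1-r)}{|1-r\langle\zeta,a_j\rangle|}.$$
Since $1-r=O(k^{-2})$, we have $b\to1$ uniformly outside each neighbourhood of $\Lambda$.

Let $W$ be the union of the lines of nonzero colour. As $q_W$ has no zero on $\Lambda$, there is a polynomial $v=1-pq_W$ with $|v|<\frac14$ on $\Lambda$. Fix a neighbourhood $O$ of $\Lambda$ on which $|v|<\frac14$ and $|F_m|<\rho$. Put
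$$\widetilde F=\frac{b}{1-v(1-b)}\,F_m.$$
On $O$ the denominator has modulus at least $\frac12$, so $|\widetilde F|<2\rho$. Outside $O$, the denominator tends uniformly to $1$ and $\widetilde F\to F_m$ uniformly as $k\to\infty$. Thus $\widetilde F$ is admissible for large $k$. It equals $F_m$ on $W$, and it vanishes on the chain and on the old lines of colour $0$. ∎

This completes the proof of Theorems A and B for $\mathbb B_2$.

## 5. Grafting and connecting in the bidisc

After composing with an automorphism of the target $U=\mathbb B$, we may assume that $c=0$. Call a function in $\mathcal A$ an *$\varepsilon$-cutoff* if all its values are within $\varepsilon$ of $[0,1]$.

**Lemma 6.** *Given $m$ and $\varepsilon>0$, there are $\varepsilon',C>0$ with the following property. If $b_1,\dots,b_m\in\mathcal A$ have norm at most $1+\varepsilon'$, there is an $\varepsilon$-cutoff $e$ with*
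$$|e|\le C\sum_j|b_j|,\qquad|1-e|\le C\min_j|1-b_j|.$$

*Proof.* Let $\varphi$ be a Riemann map of $\mathbb D$ onto a sufficiently thin convex neighbourhood of $[0,1]$, with $\varphi(0)=0$. Let $a=\varphi^{-1}(1)$, and choose $\varepsilon'$ with $|a|(1+\varepsilon')<1$. Take $e=1-\prod_j(1-\varphi(ab_j))$. ∎

For the graphs $L,L'$ of $\mu,\mu'\in PSL_2(\mathbb R)$, put $\tau(L,L')=|\operatorname{tr}(\mu^{-1}\mu')|$. This quantity is $\Gamma$-invariant. If $\tau<2$, the lines meet. If $\tau>2$, they can be moved to $\{z_2=z_1\}$ and $\{z_2=tz_1\}$, where $t>1$ and $t^{1/2}+t^{-1/2}=\tau$.

**Lemma 7.** *Given $m$ and $\varepsilon>0$, there is $\tau_0$ with the following property. Let $X$ and $Y$ each be a union of at most $m$ lines, with $\tau(L,L')\ge\tau_0$ for all lines $L\subset X$ and $L'\subset Y$. Then some $\varepsilon$-cutoff equals $0$ on $X$ and $1$ on $Y$.*

*Proof.* In the normal form above, $\kappa/\tanh(\frac14\log t)$ equals $0$ on the first line and $1$ on the second. This gives $b_{L,L'}\in\mathcal A$, equal to $0$ on $L$ and $1$ on $L'$, whose norm tends to $1$ as $\tau\to\infty$. Apply Lemma 6 to the functions $\prod_{L\subset X}b_{L,L'}$, indexed by $L'\subset Y$. ∎

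A line whose closure omits $(\infty,\infty)$ has the form
$$[\alpha,\beta,r]=\{(z_1-\alpha)(z_2-\beta)=-r^2\},\qquad\alpha,\beta\in\mathbb R,\ r>0.$$
If $L$ is the graph of $(a_{ij})\in SL_2(\mathbb R)$, let $q_L=z_2(a_{21}z_1+a_{22})-(a_{11}z_1+a_{12})$ be its defining polynomial. Matrix multiplication gives
$$\tau(L,[\alpha,\beta,r])=\frac{|q_L(\alpha,\beta)+a_{21}r^2|}{r}.\tag{4}$$
In particular,
$$\tau([\alpha,\beta,r],[\alpha',\beta',r'])=\frac{|(\alpha-\alpha')(\beta-\beta')+r^2+r'^2|}{rr'}.\tag{5}$$

### Proof of Proposition 2 in case (D)

Let $F$ realize the pattern, and let $L_1\ne L_2$ have colour $0$. Let $W$ be the union of the lines of nonzero colour. For all but finitely many $\beta\in\mathbb R$, there are distinct real $\alpha_1,\alpha_2$ with $(\alpha_j,\beta)\in\partial L_j\setminus\overline W$. Fix such a $\beta$, and put
$$L_1'=[\alpha_1,\beta,r],\qquad L_2'=\Big[\alpha_2,\ \beta-\frac{2r^2}{\alpha_2-\alpha_1},\ r\Big].$$
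By (4) and (5), $\tau(L_j,L_j')=O(r)$ and $\tau(L_1',L_2')=0$. So $L_1\cup L_1'\cup L_2'\cup L_2$ is connected for small $r$.

Also, $\tau(L,L_j')\to\infty$ as $r\to0$ for each line $L\subset W$. Choose $\varepsilon$ with $(1+\varepsilon)\|F\|<1$. For small $r$, Lemma 7 gives an $\varepsilon$-cutoff $\theta$ equal to $0$ on $L_1'\cup L_2'$ and to $1$ on $W$. Then $\theta F$ realizes the pattern with $L_1',L_2'$ added in colour $0$. Repeat finitely many times. ∎

### Proof of Proposition 1 in case (D)

Let $F$ realize $\mathcal M$, and let $Y$ be the union of its lines other than $L_0$. We may assume $Y\ne\emptyset$. Each line of $Y$ has the form $[\alpha,\beta,r]$. Let $\Xi\subset\mathbb R$ be the set of all the numbers $\alpha$ and $\beta$ that occur, and put $\varrho(\lambda)=\operatorname{dist}(\lambda,\Xi)$.

*Step 1: a cutoff for the model.* Let $\varepsilon>0$ be small. For each line of $Y$, the function $s=-i\sqrt{z_1-\alpha}\sqrt{z_2-\beta}/r$ has positive real part and equals $1$ on that line. Apply Lemma 6 to the functions $((M+1)/(M+s))^4$ with $M$ large. We obtain an $\varepsilon$-cutoff $e$ with
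$$e=1\ \text{on }Y,\qquad |e|\le C_\varepsilon\big(1+\varrho(z_1)\varrho(z_2)\big)^{-2}.\tag{6}$$

*Step 2: a row of copies.* Let $x,x'$ range over $J\cap Ry\mathbb Z$. Define $e_x,F_x,Y_x$ as in Section 4, and put $\varrho_{j,x}=\varrho((z_j-x)/y)$.

At a given point $z$, choose a nearest point of $Ry\mathbb Z$ to each of $\operatorname{Re}z_1$ and $\operatorname{Re}z_2$. Call these indices, at most two in number, *exceptional*. Let $\sum'$ denote summation over the other indices. For large $R$,
$$\sum{}'\varrho_{j,x}^{-2}\le\sum_{k\ne0}(R|k|/4)^{-2}\le\tfrac12\qquad(j=1,2).\tag{7}$$
By (6) and (7), we may take $R$ so large that $\sum'|e_x|\le\varepsilon$.

We have $\sigma_{x,y}[\alpha,\beta,r]=[x+y\alpha,x+y\beta,yr]$. So by (5) and Lemma 7, after increasing $R$, there are $\varepsilon$-cutoffs $\theta_{xx'}$, for $x\neq x'$, equal to $0$ on $Y_x$ and $1$ on $Y_{x'}$. We choose them with $\theta_{x'x}=1-\theta_{xx'}$. Put
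$$m_x=e_x\prod_{x'\ne x}(1-\theta_{xx'}e_{x'}).$$
Then $m_x=1$ on $Y_x$, $m_x=0$ on $Y_{x'}$ for $x'\ne x$, and $|m_x|\le C_0|e_x|$ with $C_0$ absolute.

For $a,b,\theta\in[0,1]$ we have
$$a(1-\theta b)+b(1-(1-\theta)a)=a+b-ab\le1.$$
Applying this to the exceptional indices gives $\sum|m_x|\le1+O(\varepsilon)$, with an absolute implied constant. Now fix $\varepsilon$, and then $R$, so that for some $\rho<1$ and all $J$ and $y$,
$$\sum|m_x|\le2,\qquad\|F\|\sum|m_x|\le\rho.\tag{8}$$

*Step 3: attaching the row.* Let $X$ be the union of the lines of $\mathcal P$ other than $L_0$. Let $Z$ be a finite set that contains all real $x$ with $(x,x)\in\overline X$, and such that $H$ extends continuously to $((\mathbb H\cup\mathbb R)\setminus Z)^2$. Suppose that $J\cap Z=\emptyset$.

Let $\eta>0$ be small. Choose $N$ with $(3/4)^N<\eta$, and put $\varepsilon_1=\eta/N$. Apply Lemma 6 to the functions $(it/(z_j-\xi+it))^2$, for $j=1,2$ and $\xi\in\Xi$, with $t>0$ small. This gives an $\varepsilon_1$-cutoff $p$ and a number $\omega\in(0,1)$ such that
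$$|p|\le\varepsilon_1\big(\varrho(z_1)^{-2}+\varrho(z_2)^{-2}\big),\qquad |1-p|<\varepsilon_1\ \text{ where }\min_j\varrho(z_j)<\omega.$$
Put $p_x=p\circ\sigma_{x,y}^{-1}$. By (7), $\sum'|p_x|\le\varepsilon_1$.

By (4), the value of $\tau$ between a line of $X$ and a line of $Y_x$ tends to infinity as $y\to0$, uniformly for $x\in J$. So for small $y$ there are $\varepsilon_1$-cutoffs $\theta_x$ equal to $0$ on $X$ and $1$ on $Y_x$. Define
$$H^\flat=H\prod_x(1-\theta_xp_x)^N,\qquad n_x=\theta_x^Nm_x,$$
$$H_y=H^\flat\Big(1-\sum_xn_x\Big)+\sum_xn_xF_x.$$
Then $H_y=H$ on $X$, $H_y=F_x$ on $Y_x$, and $H_y=0$ on $L_0$. On a compact subset of $\Omega$, each $e_x$ and $p_x$ is $O(y^2)$, and there are $O(1/y)$ indices. So $H_y\to H$ locally uniformly.

*Step 4: the bound $\|H_y\|<1$.* The constants in $O(\eta)$ below are absolute. Each $\theta_x^N$, and every subproduct of $\prod(1-\theta_xp_x)^N$, has modulus at most $1+O(\eta)$. We claim that for small $y$, at every point $z$,
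$$|H^\flat|=O(\eta)\qquad\text{or}\qquad\sum|n_x|=O(\eta).\tag{9}$$

The map $H$ is continuous and zero at the points of $\ell(J)$. So there is $r_0>0$ such that $|H(z)|<\eta$ whenever $\max_j|z_j-x|<r_0$ for some $x\in J$. At such points the first alternative holds.

At any other point, $\max_j\varrho_{j,x}\ge r_0/(2y)$ for every index $x$. By (6), the indices with $\min_j\varrho_{j,x}\ge\omega$ contribute $O(y^2)\cdot O(1/y)$ to $\sum|n_x|$. This is less than $\eta$ for small $y$.

The remaining indices are exceptional by (7), so there are at most two of them. They satisfy $|1-p_x|<\varepsilon_1$. If one of them has $\operatorname{Re}\theta_x>\frac12$, then $|1-\theta_xp_x|\le\frac34$, and the first alternative holds. Otherwise $|\theta_x|\le\frac34$ for each of them, and the second alternative holds. This proves (9).

By (8) and (9), $\|H_y\|\le\max(\|H\|,\rho)+O(\eta)$. This is less than $1$ if $\eta$ was chosen small enough. ∎

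We have proved $\mathbb D^2\succ\mathbb B_2$.

## 6. Other domains

Coordinate projections give $\mathbb D^d\succ\mathbb D^2$ and $\mathbb B_d\succ\mathbb B_2$. By transitivity, the following lemma completes the proof of Theorem B.

**Lemma 8.** *If $\Omega\subset\mathbb C^d$ is a bounded domain with $C^2$ boundary, then $\Omega\succ\mathbb B_d$.*

*Proof.* Take a boundary point farthest from some fixed point. In suitable affine coordinates $z=(z_1,z')$ centred there, we have $\operatorname{Re}z_1\ge c|z|^2$ on $\overline\Omega$ for some $c>0$, and near $0$ the domain is given by
$$\operatorname{Re}z_1>\operatorname{Re}Q(z')+|z'|^2+o(|z_1|+|z'|^2).$$
Here $Q$ is a holomorphic quadratic form with $|Q(z')|\le(1-c)|z'|^2$.

For $M>0$ put $h=z_1-Q(z')/(1+Mz_1)$. On $\overline\Omega$, both $1/(1+Mz_1)$ and $Mz_1/(1+Mz_1)$ have modulus at most $1$. Thus, as $z\to0$ in $\overline\Omega$,
$$\operatorname{Re}h\ge|z'|^2+\operatorname{Re}\frac{Mz_1Q(z')}{1+Mz_1}-o(|h|+|z'|^2),$$
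uniformly in $M$. So $\operatorname{Re}h\ge\frac c2|z'|^2-\frac12|h|$ on a neighbourhood of $0$ in $\overline\Omega$ that is independent of $M$. Fix $M$ so large that $\operatorname{Re}h>0$ on the rest of $\overline\Omega$. On $\overline\Omega$ we then have:

- $h$ vanishes only at $0$;
- $|h+t|\ge(|h|+t)/2$ for $t>0$;
- $|z'|^2-\operatorname{Re}h\le o(|h|)$ as $z\to0$.

Define $\kappa_t=(h-t,\,2\sqrt t\,z')/(h+t)$. Then $\kappa_t(0)=(-1,0)$, and $\kappa_t\to(1,0)$ uniformly outside each neighbourhood of $0$ as $t\to0$. The identity
$$|\kappa_t|^2-1=\frac{4t(|z'|^2-\operatorname{Re}h)}{|h+t|^2}$$
shows that $\limsup_{t\to0}\|\kappa_t\|\le1$.

In the local coordinates $(h,z')$, the domain is $\operatorname{Re}h>|z'|^2+o(|h|+|z'|^2)$. Let $\iota_t(\zeta)$ be the point with
$$h=t\frac{1+\zeta_1}{1-\zeta_1},\qquad z'=\frac{\sqrt t\,\zeta'}{1-\zeta_1}.$$
On any compact subset of $\mathbb B_d$ and for small $t$, the map $\iota_t$ takes values in $\Omega$ and satisfies $\kappa_t\circ\iota_t=\mathrm{id}$. It also tends uniformly to $0$ there.

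The maps
$$f_n(\zeta)=\Big(1-\frac1n\Big)\frac{1-\zeta_1^2}{1+\frac1n-\zeta_1^2}\,\zeta$$
are holomorphic near $\overline{\mathbb B_d}$ and have norm less than $1$ on it. They vanish at $(\pm1,0)$ and tend to the identity locally uniformly in $\mathbb B_d$.

Put $K_n=(1-\frac1n)\overline{\mathbb B_d}$ and $F_n=\sum_{j\le n}f_j\circ\kappa_{t_j}$. The map $F_{n-1}$ is continuous on $\overline\Omega$ and vanishes at $0$, while $f_n\circ\kappa_t\to0$ uniformly away from $0$. So we can choose $t_n$ inductively so that:

- $\|F_n\|<1$;
- $|F_{n-1}\circ\iota_{t_n}|<1/n$ on $K_n$;
- $|f_n\circ\kappa_{t_n}|<2^{-n}$ on $\bigcup_{j<n}\iota_{t_j}(K_j)$ and on the $n$-th set of a compact exhaustion of $\Omega$.

Then $F=\lim F_n$ satisfies $\|F\|\le1$ and $F\circ\iota_{t_n}\to\mathrm{id}$ locally uniformly. Being nonconstant, $F$ maps $\Omega$ into $\mathbb B_d$. Take $\Phi g=\lim_ng\circ\iota_{t_n}$ along a free ultrafilter. ∎

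## 7. Lebesgue decompositions

Clouâtre and Hartz [CH, Section 6] leave open whether $H^\infty(\mathbb B_d)$ and $H^\infty(\mathbb D^d)$ admit a *Lebesgue decomposition*. This means that the weak-$*$ continuous functionals form an $\ell^1$-summand of the dual. For $d=1$ this is a theorem of Andô. In higher dimensions, the presence of many boundary circles again gives a negative answer.

**Proposition 9.** *For $d\ge2$, neither $H^\infty(\mathbb B_d)$ nor $H^\infty(\mathbb D^d)$ admits a Lebesgue decomposition.*

*Proof.* Let $\Omega$ be either domain. Let $\xi_k\in\partial\Omega$ be a positive multiple of $(1,e^{i/k},0,\dots,0)$, and put $l_k(z)=\langle z,\xi_k\rangle/|\xi_k|^2$. Then $\|l_k\|=1$, and the sets $\{|l_k|=1\}\cap\overline\Omega$ have pairwise disjoint neighbourhoods $O_k$.

Choose $N_1<N_2<\cdots$ with $|l_k|^{N_k}\le2^{-k}$ on $\overline\Omega\setminus O_k$. The functions $f_n=\sum_{k\ge n}l_k^{N_k}$ satisfy $\|f_n\|\le1+2^{1-n}$ and tend weak-$*$ to $0$.

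Let $\varphi(f)$ be the limit, along a free ultrafilter in $k$, of the $N_k$-th Taylor coefficient of $\lambda\mapsto f(\lambda\xi_k)$. Then $\varphi(f_n)=1=\|\varphi\|$. If a Lebesgue decomposition existed, the singular part of $\varphi$ would therefore have norm $1$, so $\varphi$ would be singular. The functional $f\mapsto f(0)+\frac12\varphi(f)$ would then have norm $\frac32$.

But Wiener's inequality $|a_N|\le1-|a_0|^2$, valid for $N\ge1$ and all $\sum a_n\lambda^n$ in the unit ball of $H^\infty(\mathbb D)$, shows that this norm is $1$. ∎
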